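\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pt}{(\widetilde P_{n-1})}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{A geometric characterization of compactness of the $\dbar$-Neumann problem in $\C^2$ and on $(0,n-1)$-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the Neumann operator $N_{n-1}$ of a smooth bounded pseudoconvex domain in $\C^n$ is compact. For $n=2$ this is the whole compactness problem. Compactness fails exactly when the boundary is approached by complex hypersurfaces whose first Dirichlet eigenvalues stay bounded and whose sheets leave gaps comparable to their distance from the boundary. We also prove a converse to McNeal's theorem: compactness forces property $\Pt$ on every compact null subset of the boundary, and is equivalent to $\Pt$ if the Levi form vanishes only on a null set.
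\end{abstract}

\maketitle

\section{Introduction and main results}

Which geometric feature of the boundary is responsible when the $\dbar$-Neumann operator $N_q$ of a smooth bounded pseudoconvex domain $\Omega\subseteq\C^n$ fails to be compact? The classical candidate is a $q$-dimensional complex manifold in $b\Omega$; see \cite{FS01} and Chapter 4 of \cite{Str10} for background. The following is known about this candidate and its substitutes.

\begin{itemize}
\item[(a)] On convex domains it is the only obstruction, by work of Fu and Straube \cite{FS98}. Zimmer \cite{Zim21} studied the same question on domains with bounded intrinsic geometry.

\item[(b)] It is an obstruction if $q=n-1$ (for $n=2$ this goes back to Catlin, see \cite{FS01}), and more generally if $b\Omega$ is strictly pseudoconvex transversally to the manifold at one point (\cite{SS06}, and Theorem 4.21 of \cite{Str10}). For $n=3$ and $q=1$, Dall'Ara \cite{Dal17} relaxed this hypothesis to finite regular $2$-type.

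\item[(c)] It need not be an obstruction if $q<n-1$. Wang, Yuan and Zhang \cite{WYZ26} recently found a domain in $\C^3$ with compact $N_1$ and an analytic disc in its boundary.

\item[(d)] It is not the only obstruction, even in $\C^2$, as an example of Matheos shows \cite{Mat98}.

\item[(e)] Compactness follows from Catlin's property $(P)$ \cite{Cat84}, from McNeal's property $(\widetilde P)$ \cite{McN02}, and, in $\C^2$, from Straube's conditions on complex tangential flows \cite{Str04}. On complete Hartogs domains in $\C^2$ it is equivalent to $(P)$ and to $(\widetilde P)$, by results of Christ and Fu \cite{CF05} and of Fu and Straube \cite{FS02}. The relation between compactness and $(\widetilde P)$ on general domains is raised as a problem in \cite{Str04}.
\end{itemize}

To our knowledge, no geometric condition has been shown to be both necessary and sufficient on all smooth bounded pseudoconvex domains, even in $\C^2$. We give such a condition for $q=n-1$. It says that complex hypersurfaces are the only obstruction after all, provided they are allowed to lie near the boundary and to have many sheets.

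By a \emph{complex hypersurface} we mean a locally closed complex submanifold $Z\subseteq\C^n$ of dimension $n-1$. Its first Dirichlet eigenvalue, for the induced metric, is
\[
\lambda(Z):=\inf\left\{\int_Z|\nabla h|^2\colon h\in C_c^\infty(Z,\R),\ \int_Zh^2=1\right\}.
\]
We write $\Pi$ for the nearest point projection onto $b\Omega$. A set $\Gamma\subseteq b\Omega$ is \emph{$c$-porous at scale $\delta$} if for every $x\in b\Omega$ there is $y\in b\Omega$ with $|y-x|\le\delta$ and $\dist(y,\Gamma)\ge c\delta$.

\begin{thm}\label{main}
Let $\Omega\subseteq\C^n$, $n\ge2$, be a smooth bounded pseudoconvex domain. Then $N_{n-1}$ fails to be compact if and only if there are $c>0$, positive numbers $\delta_k\to0$ and complex hypersurfaces $Z_k\subseteq\Omega$ such that:
\begin{enumerate}
\item[(i)] every point of $Z_k$ is within distance $\delta_k$ of $b\Omega$,
\item[(ii)] $\sup_k\lambda(Z_k)<+\infty$,
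\item[(iii)] $\Pi(Z_k)$ is $c$-porous at scale $\delta_k$.
\end{enumerate}
The ``if'' part does not require $Z_k\subseteq\Omega$.
\end{thm}

Our second result concerns potential theory. If $W\subseteq\C^n$ is a complex hyperplane through $0$, let $\nabla_W\phi$ be the orthogonal projection of $\nabla\phi$ onto $W$. Let $\Delta_W\phi$ be the trace on $W$ of the real Hessian of $\phi$, which is four times the trace on $W$ of the complex Hessian. A compact set $K$ has \emph{property $\Pt$} if for every $A>0$ there is a smooth real function $\phi$ such that, in a neighborhood of $K$,
\begin{equation}\label{Pt}
\Delta_W\phi\ge A+|\nabla_W\phi|^2\qquad\text{for every }W.
\end{equation}
Up to multiplying $\phi$ by a constant, this is McNeal's condition (large Hessian and self-bounded gradient) in degree $n-1$, in its form for compact sets \cite{FS02,Str10}. For $n=2$ it is property $(\widetilde P)$.

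\begin{thm}\label{second}
Let $\Omega$ be as above, and let $\Sigma$ be the set of boundary points where the Levi form is zero.
\begin{enumerate}
\item If $N_{n-1}$ is compact, then every compact subset of $b\Omega$ of surface measure zero has property $\Pt$.
\item If $\Sigma$ has surface measure zero, then $N_{n-1}$ is compact if and only if $b\Omega$ has property $\Pt$.
\item In general, $b\Omega$ has property $\Pt$ if and only if no sequence of complex hypersurfaces in $\Omega$ satisfies (i) and (ii) with $\delta_k\to0$.
\end{enumerate}
\end{thm}

Let us comment on these statements.

\begin{itemize}
\item[(a)] A small piece of a complex hypersurface lying in $b\Omega$ is porous at all small scales. The known obstruction is thus the case of a constant sequence $Z_k$.

\item[(b)] Examples like that of Matheos show how (i)--(iii) can hold without discs. Take points $p_j$ dense in the unit disc $\mathbb D$. Take discs $D_j$ centered at $p_j$, so small that the domains $U_k:=\mathbb D\setminus\bigcup_{j\le k}\overline D_j$ have bounded first eigenvalues. Let $u_j$ be smooth, strictly subharmonic in $D_j$, and equal to $\log|z-p_j|$ elsewhere. Put $u=\sum u_j/m_j$, where the integers $m_j$ grow fast and $m_j$ divides $m_{j+1}$. Suppose that over $\overline{\mathbb D}$ the boundary is $\{|w|=e^{-u(z)}\}$. Then the curves
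\[
Z_k=\Big\{z\in U_k,\ w^{m_k}\prod_{j\le k}(z-p_j)^{m_k/m_j}=1\Big\}
\]
are within $o(1/m_k)$ of the boundary, and consist locally of $m_k$ equally spaced graphs of bounded slope. They satisfy (i)--(iii) with $\delta_k=1/m_k$.

\item[(c)] In this example a turn around $D_j$ moves one sheet of $Z_k$ to another, and the divisibility of the $m_j$ keeps the gaps open. Condition (iii) is a geometric counterpart of the flux resonance exploited in \cite{CF05}. By Theorem \ref{second}, it is the only difference between the failure of compactness and the failure of $\Pt$.

\item[(d)] In $\C^2$, part (2) of Theorem \ref{second} covers every domain whose points of infinite type form a null set. Indeed, the Levi form vanishes to infinite order at each density point of $\Sigma$.

\item[(e)] Compactness of $N_q$ implies that of $N_{q+1}$ (Proposition 4.5 of \cite{Str10}). So the hypersurfaces of Theorem \ref{main} obstruct compactness in every degree $q\le n-1$. If the Levi form satisfies the comparable eigenvalues condition at level $q$, they are the only obstruction in degree $q$, by Theorem 3 of \cite{CSS20}. We do not characterize compactness for $q<n-1$ in general. The example of \cite{WYZ26} shows that replacing hypersurfaces by $q$-dimensional manifolds would give a false statement.
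\end{itemize}

\subsection{Structure of the paper}
Section \ref{reduction} reduces compactness of $N_{n-1}$ to a property of scalar functions on $b\Omega$. This step is close to known results on maximal estimates \cite{Der78,CSS20} and on the passage between a domain and its boundary \cite{Kha16}. We include a proof because we need a frequency localized form of it.

The new steps are the two passages between functions and hypersurfaces. In Section \ref{shadow-sec} we blur a hypersurface at the scale of its distance from the boundary and take the square root of the resulting density, as in the convexity of Fisher information. In Section \ref{porous-sec} we cut a porous set out of an oscillating function, and find a hypersurface above it by approximating $i\partial\dbar(-\log\dist(\cdot,b\Omega))$ with divisors. Testing estimates on complex manifolds near the boundary is an idea of Catlin \cite{Cat83}, who used it for subellipticity.

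Sections \ref{proof1} and \ref{proof2} prove the two theorems. The latter combines the classical link between first eigenvalues and positive supersolutions with the regularization method of Kohn and Nirenberg \cite{KN65}. Two standard tools are collected in the appendices.

\section{Reduction to the boundary}\label{reduction}

Put $M=b\Omega$ and $d=2n-1$. Let $\rho$ be the signed distance to $M$, negative in $\Omega$, and let $r=-\rho$. On a collar $|\rho|\le r_0$ we define
\[
\nu=\nabla\rho,\qquad T=J\nu,\qquad H=\{\nu,T\}^\perp,
\]
where $J$ is multiplication by $i$. These objects are constant along normal segments. The differential $d\Pi_z$ is the orthogonal projection onto $T_{\Pi z}M$, up to $O(|\rho(z)|)$. The function
\[
\ell:=\Delta_H\rho|_M
\]
is a positive multiple of the trace of the Levi form. Thus $\ell\ge0$ and $\Sigma=\{\ell=0\}$. Unlabeled norms are $L^2$ norms. Constants implicit in $\lesssim$ never depend on the scales $\delta,\tau$ or on the index of a sequence.

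We say that $M$ is \emph{horizontally compact} if every sequence of Lipschitz functions on $M$ that is bounded for
\[
\|m\|_H^2:=\int_M|m|^2+|\nabla_Hm|^2
\]
has a subsequence converging in $L^2(M)$. The aim of this section is the following.

\begin{prop}\label{scalar}
$N_{n-1}$ is compact if and only if $M$ is horizontally compact.
\end{prop}

We use the coordinates $(x,r)\mapsto x-r\nu(x)$ on the collar. For $g\in C^\infty(\overline\Omega)$ supported in $\{r<r_0\}$, set
\[
E(g):=\int_0^{r_0}\!\!\int_M\Big(|g|^2+|\nabla_Hg|^2+|(\partial_r-iT)g|^2+r^2|\nabla_Mg|^2\Big)\,dr,
\]
where $\nabla_H$, $T$ and $\nabla_M$ act on the function $g(\cdot,r)$ on $M$.

\begin{lem}\label{energy}
$N_{n-1}$ is compact if and only if every sequence on which $E$ is bounded has a subsequence converging in $L^2(\Omega)$.
\end{lem}

\begin{proof}
We first check that
\begin{equation}\label{Eequiv}
E(g)\approx\|g\|^2+\|\dbar g\|^2+\|\partial g\wedge\partial\rho\|^2.
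\end{equation}
The quantities $|\dbar g|+|\partial g\wedge\partial\rho|$ and $|\nabla_Hg|+|(\partial_r-iT)g|$ control each other up to errors $O(r|\nabla_Mg|)$. Moreover $\|\partial f\|=\|\dbar f\|$ if $f$ vanishes on $M$. Taking $f=rg$ gives $\|r\nabla g\|\lesssim\|g\|+\|\dbar g\|$, and \eqref{Eequiv} follows.

We use three facts from Chapter 2 and Proposition 4.2 of \cite{Str10}. The operator $N_{n-1}$ is compact if and only if $\operatorname{Dom}\dbar\cap\operatorname{Dom}\dbar^*$, with the graph norm, embeds compactly in $L^2$. Forms smooth up to the boundary are dense in this space. Finally, the graph norm controls the $L^2$ norm of each $\partial/\partial\overline z_k$ derivative of each coefficient.

Write a smooth $(0,n-1)$-form as $u=\sum_j(-1)^{j-1}\alpha_j\widehat{d\overline z_j}$, where $\widehat{d\overline z_j}$ is the product of the $d\overline z_k$ with $k\neq j$. Put $\alpha=\sum_j\alpha_jdz_j$. Then $u\in\operatorname{Dom}\dbar^*$ if and only if $\alpha\wedge\partial\rho=0$ on $M$, and in that case
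\[
|\dbar u|\approx\Big|\sum_j\partial_{\overline z_j}\alpha_j\Big|,\qquad|\dbar^*u|\approx|\partial\alpha|.
\]
If $\alpha=g\,\partial\rho$, then $\|u\|\approx\|g\|$, and the graph norm of $u$ is $\lesssim E(g)^{1/2}$. This proves the ``only if'' part.

Conversely, let $u$ range over a bounded set for the graph norm. Put $g=\chi\langle\alpha,\partial\rho\rangle/|\partial\rho|^2$, where the cutoff $\chi$ is supported in $\{r<r_0\}$ and equals $1$ near $M$. Then $\|\dbar g\|$ is bounded. The coefficients of $\alpha'=\alpha-g\,\partial\rho$ vanish on $M$ and have bounded $\dbar$, so $\alpha'$ is bounded in $W^1(\Omega)$. Hence $\partial g\wedge\partial\rho=\partial\alpha-\partial\alpha'$ is bounded in $L^2$, and $E(g)$ is bounded. The forms $\alpha'$ are precompact in $L^2$ by Rellich's lemma, and the functions $g$ are precompact by assumption.
\end{proof}

Every point of $M$ has a neighborhood $O$ with coordinates $x=(x',t)\in\R^{d-1}\times\R$ in which $T=\partial_t$. There $H$ is spanned by real vector fields
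\[
X_j=\partial_{x_j}+a_j\partial_t\qquad(1\le j\le d-1).
\]
Shrinking $O$, we may assume that $a_j\in C_c^\infty(\R^d)$. The brackets $[X_j,X_k]$ are multiples of $\partial_t$. Also $\ell=-\sum_i\langle[e_i,Je_i],T\rangle$ for a local unitary frame $e_1,\dots,e_{n-1}$ of $H$. Therefore
\begin{equation}\label{bracket}
\ell\,\partial_t=\sum_{j,k}c_{jk}[X_j,X_k]\quad\text{on }O,
\end{equation}
with smooth coefficients. We write $D=-i\partial_t$. The \emph{spectrum} of a function on $\R^d$ is the set of frequencies in $t$ on which its Fourier transform is supported.

\begin{lem}\label{packets}
Suppose that $M$ is not horizontally compact. Then there are a chart $O$ as above, a cutoff $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$, and a constant $C$ with the following property. For arbitrarily large $\tau$ there is a Schwartz function $b$ on $\R^d$, with spectrum in $[\tau,1.02\tau]$, such that
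\begin{gather}
\|b\|=1,\qquad\|X_jb\|\le C,\qquad\|(1-\zeta)b\|^2\le C/\tau,\label{b1}\\
\int\zeta\ell|b|^2\le C/\tau.\label{b2}
\end{gather}
\end{lem}

\begin{proof}
By smoothing and a partition of unity, there is a sequence of smooth real functions $m_k$, supported in a fixed compact subset of a chart, which is bounded for $\|\cdot\|_H$ and not precompact in $L^2$. Choose $\zeta=1$ on this compact set.

If $p\in C_c^\infty(\R)$ and $R\geq1$ are fixed, then $\zeta p(D/R)m_k$ is bounded in $W^1$ by Proposition \ref{comm}, hence precompact in $L^2$. So there is $\eps>0$ such that, for every $R$, some $m=m_k$ satisfies $\|1_{\{|D|>2R\}}m\|^2\ge2\eps$. Since $m$ is real, $\|1_{\{D>2R\}}m\|^2\ge\eps$.

Now choose a real $p\in C_c^\infty(1,1.02)$ with $\int p(s)^2ds/s=1$, and put $P_\tau=p(D/\tau)$. Plancherel's theorem gives
\[
\int_R^\infty\|P_\tau m\|^2\frac{d\tau}\tau\ge\eps.
\]
We have $X_jP_\tau m=P_\tau X_jm+[a_j,P_\tau]\partial_tm$ and $(1-\zeta)P_\tau m=[P_\tau,\zeta]m$. By Plancherel's theorem and Proposition \ref{comm},
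\[
\int_1^\infty\Big(\sum_j\|X_jP_\tau m\|^2+\tau\|(1-\zeta)P_\tau m\|^2\Big)\frac{d\tau}\tau\lesssim\|m\|_H^2\lesssim1.
\]
Comparing the two integrals, we find $\tau\ge R$ such that $b=P_\tau m/\|P_\tau m\|$ satisfies \eqref{b1}, with $C$ independent of $R$.

Proposition \ref{comm} and the identity $\partial_{x_j}=X_j-a_j\partial_t$ also show that \eqref{b1} implies
\begin{equation}\label{stable}
\|X_j\,q(D/\tau)b\|+\tau^{1/2}\|(1-\zeta)q(D/\tau)b\|+\tau^{-1}\|\nabla q(D/\tau)b\|\lesssim1,
\end{equation}
uniformly for $q$ in a bounded subset of $C_c^\infty(\R)$.

It remains to arrange \eqref{b2}. By \eqref{bracket} and one integration by parts, $|\langle\zeta\ell Db,b\rangle|\lesssim1$. Take a real $q$ with $q(\xi)=\sqrt\xi$ on $[1,1.02]$, and let $Q=q(D/\tau)$. Then $Db=\tau Q^2b$, so
\[
\tau\int\zeta\ell|Qb|^2=\langle\zeta\ell Db,b\rangle+\tau\langle[Q,\zeta\ell]Qb,b\rangle\lesssim1.
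\]
Since $\|Qb\|\ge1$, the function $Qb/\|Qb\|$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{scalar}]
Assume that $M$ is horizontally compact and that $E(g_k)$ is bounded. Given $\eps>0$, there is a finite rank spectral projection $B$ of the Laplacian of $M$ such that $\|m-Bm\|\le\eps\|m\|_H$ for all $m$. Applying this for each $r$, we get $\|g_k-Bg_k\|\lesssim\eps$. Since $BT$ is bounded on $L^2(M)$,
\[
\partial_rBg_k=B(\partial_r-iT)g_k+iBTg_k
\]
is bounded in $L^2$. So $Bg_k$ is a bounded sequence in $W^1(0,r_0)$ with values in a finite-dimensional space, and it is precompact in $L^2$. As $\eps$ is arbitrary, $g_k$ is precompact. Lemma \ref{energy} shows that $N_{n-1}$ is compact.

Assume now that $M$ is not horizontally compact. With $b$ as in Lemma \ref{packets}, and a cutoff $\chi(r)$ supported in $\{r<r_0\}$ and equal to $1$ near $0$, put
\[
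g=\tau^{1/2}\chi(r)\zeta(x)\,e^{-rD}b.
\]
Fix $q_0\in C_c^\infty(3/4,2)$ equal to $1$ on $[1,1.02]$. The functions $q_s(\xi)=e^{-s(\xi-1/2)}q_0(\xi)$, $s\ge0$, form a bounded subset of $C_c^\infty(\R)$, and
\[
e^{-rD}b=e^{-r\tau/2}q_{r\tau}(D/\tau)b,\qquad(\partial_r-i\partial_t)e^{-rD}b=0.
\]
Hence \eqref{stable} gives $E(g)\lesssim\int_0^\infty\tau e^{-r\tau}(1+r^2\tau^2)\,dr\lesssim1$. It also gives $\|\zeta e^{-rD}b\|\ge e^{-2}-O(\tau^{-1/2})$ for $r\le1/\tau$, so that $\|g\|\gtrsim1$. On the other hand, $g\to0$ in $L^2_{\rm loc}(\Omega)$ as $\tau\to\infty$. By Lemma \ref{energy}, $N_{n-1}$ is not compact.
\end{proof}

\section{From complex hypersurfaces to functions}\label{shadow-sec}

Two elementary facts will be used. First, the orthogonal projections onto a complex hyperplane $W$ and onto $H$ differ in norm by $|\nabla_W\rho|$. Second, a complex hypersurface $Z$ is minimal, so the Laplace--Beltrami operator of $Z$ sends $f|_Z$ to $\Delta_{TZ}f$. In particular, if $e\in\C^n$ is a constant vector, its tangential part $e^\top$ is divergence-free on $Z$.

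\begin{lem}\label{shadow}
Fix $0<c\le1$ and $A>0$. Let $\delta$ be small, and let $Z$ be a complex hypersurface with $|\rho|\le\delta$ on $Z$ and $\lambda(Z)<A$. Then there is a Lipschitz function $m$ on $M$ such that
\[
\|m\|=1,\qquad\|\nabla_Hm\|\le C(\Omega,c,A),
\]
and $m(x)=0$ whenever $\dist(x,\Pi(Z))\ge c\delta$.
\end{lem}

\begin{proof}
Choose $h\in C_c^\infty(Z,\R)$ with $\int_Zh^2=1$ and $\int_Z|\nabla h|^2\le A$. Let $\beta=|\nabla_{TZ}\rho|$. We claim that $Z$ is almost complex tangential on average:
\begin{equation}\label{angle}
\int_Zh^2\beta^2\lesssim\delta^2.
\end{equation}
Indeed, $\Delta_{TZ}\rho=\ell\circ\Pi+O(\delta+\beta)\ge-C(\delta+\beta)$ by pseudoconvexity. Since $0\le\rho+\delta\le2\delta$, integration by parts on $Z$ gives
\begin{align*}
\int_Zh^2\beta^2&=-\int_Z(\rho+\delta)\big(h^2\Delta_{TZ}\rho+2h\langle\nabla h,\nabla_{TZ}\rho\rangle\big)\\
&\lesssim\delta^2+\delta\Big(\int_Zh^2\beta^2\Big)^{1/2},
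\end{align*}
and \eqref{angle} follows.

Let $\sigma=c\delta$. Take a nonnegative $\kappa\in C_c^\infty(\C^n)$, supported in the open unit ball and equal to $1$ near $0$. For $x\in M$ define
\[
k(x,z)=\kappa\Big(\frac{x-\Pi z}\sigma\Big),\qquad F(x)=\sigma^{-d}\int_Zk(x,\cdot)^2h^2.
\]
Then $\int_MF\approx1$, and $F(x)=0$ if $\dist(x,\Pi(Z))\geq\sigma$. The function $\sqrt F$ is Lipschitz, being the norm of a Lipschitz map into $L^2(Z)$.

Fix $x\in M$ and a unit vector $e\in H_x$, regarded as a constant vector field. At a point $z\in Z$ with $|\Pi z-x|\le\sigma$ we have $|e-e^\top|\lesssim\delta+\beta$, and hence $|e-d\Pi_z(e^\top)|\lesssim\delta+\beta$. Thus the derivatives of $k$ in the two variables almost cancel:
\[
|\partial_e^xk+\partial_{e^\top}^zk|\lesssim1+\beta/\delta.
\]
Because $e^\top$ is divergence-free,
\[
\sigma^d\partial_eF(x)=\int_Z2k\,(\partial_e^xk+\partial_{e^\top}^zk)\,h^2+\int_Zk^2\,\partial_{e^\top}(h^2).
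\]
Put $\gamma=(1+\beta/\delta)|h|+|\nabla h|$, so that $\int_Z\gamma^2\lesssim1$ by \eqref{angle}. The Cauchy--Schwarz inequality yields
\[
|\nabla_HF(x)|^2\lesssim F(x)\,\sigma^{-d}\int_{\{z\in Z\colon|\Pi z-x|\le\sigma\}}\gamma^2.
\]
Dividing by $F$ and integrating over $\{F>0\}$, we obtain $\|\nabla_H\sqrt F\|\lesssim1$. We take $m=\sqrt F/\|\sqrt F\|$.
\end{proof}

\section{From functions to complex hypersurfaces}\label{porous-sec}

For a real Lipschitz function $v$ on $M$ and $\delta>0$, define
\[
\EE_\delta(v):=\int_M|\nabla_Hv|^2+\Big(1+\frac\ell\delta\Big)\big(v^2+\delta^2|\nabla_Mv|^2\big).
\]

\begin{lem}\label{divisor}
Let $\delta$ be small, let $v\not\equiv0$ be as above, and let $V\subseteq M$ be an open neighborhood of its support. Then there is a complex hypersurface $Z\subseteq\{\delta<r<2\delta\}\cap\Pi^{-1}(V)$ with
\[
\lambda(Z)\le C(\Omega)\,\EE_\delta(v)/\|v\|^2.
\]
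\end{lem}

\begin{proof}
By approximation in $W^1(M)$ we may assume that $v$ is smooth. Fix a real nonzero $\chi\in C_c^\infty(1,2)$ and put $h=(v\circ\Pi)\,\chi(r/\delta)$. Then
\begin{equation}\label{hbounds}
\int_\Omega h^2\approx\delta\|v\|^2,\qquad\int_\Omega|\nabla_Hh|^2+\Big(1+\frac{\ell\circ\Pi}\delta\Big)\delta^2|\nabla h|^2\lesssim\delta\,\EE_\delta(v).
\end{equation}
Let $\omega$ be the Euclidean K\"ahler form, and set
\[
\Theta_0=h^2\omega^{n-1},\qquad\Theta_1=i\partial h\wedge\dbar h\wedge\omega^{n-2}.
\]
Up to positive dimensional constants, the integrals of these forms over a complex hypersurface $Z$ are $\int_Zh^2$ and $\int_Z|\nabla_{TZ}h|^2$.

By Oka's lemma, $\Psi=-\log\dist(\cdot,M)$ is plurisubharmonic in $\Omega$. Consider its complex Hessian $S\geq0$ at a point of the support of $h$, in unitary coordinates in which $H=\{z_n=0\}$. We have $S_{j\overline k}=\rho_{j\overline k}/r+\rho_j\rho_{\overline k}/r^2$. So, if $S'$ is the block of $S$ corresponding to $H$,
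\[
S_{n\overline n}\approx\delta^{-2},\qquad\tr S'\lesssim1+\frac{\ell\circ\Pi}\delta.
\]
Let $\xi=(\xi',\xi_n)$ be the vector dual to $\partial h$. Again up to dimensional constants, the densities of $i\partial\dbar\Psi\wedge\Theta_0$ and $i\partial\dbar\Psi\wedge\Theta_1$ are
\[
h^2\tr S\qquad\text{and}\qquad|\xi|^2\tr S-\langle S\xi,\xi\rangle.
\]
The second expression is monotone in $S$, and $S\le2(S'\oplus S_{n\overline n})$ because $S\geq 0$. It is therefore at most $2S_{n\overline n}|\xi'|^2+2|\xi|^2\tr S'$. By \eqref{hbounds},
\[
\int i\partial\dbar\Psi\wedge\Theta_0\gtrsim\delta^{-1}\|v\|^2,\qquad\int i\partial\dbar\Psi\wedge\Theta_1\lesssim\delta^{-1}\EE_\delta(v).
\]

Proposition \ref{lelong} now provides a complex hypersurface $Z'$, closed in $\Omega$, with
\[
\int_{Z'}h^2>0,\qquad\int_{Z'}|\nabla_{TZ'}h|^2\lesssim\frac{\EE_\delta(v)}{\|v\|^2}\int_{Z'}h^2.
\]
Let $Z$ be its intersection with the open set $\{\delta<r<2\delta\}\cap\Pi^{-1}(V)$. Then $h|_Z\in C_c^\infty(Z)$, and the lemma follows.
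\end{proof}

To obtain porous hypersurfaces we need functions with porous support. The function $b$ of Lemma \ref{packets} almost changes sign under a shift by half a wavelength. We keep only the region where a smoothing of its real part is clearly positive before the shift and clearly negative after it.

\begin{lem}\label{porous}
Suppose that $M$ is not horizontally compact. Then there are $c>0$ and $C\ge2$ with the following property. For arbitrarily small $\delta$ there is a real Lipschitz function $v\not\equiv0$ with $\EE_\delta(v)\le C\|v\|^2$, whose support has an open neighborhood that is $c$-porous at scale $C\delta$.
\end{lem}

\begin{proof}
Take $\zeta$, $\tau$ and $b$ from Lemma \ref{packets}, and let $\delta=1/\tau$. For functions on $\R^d$ put
\[
\tn f^2:=\int\sum_j|X_jf|^2+\Big(1+\frac{\zeta\ell}\delta\Big)\big(|f|^2+\delta^2|\nabla f|^2\big).
\]
The functions $a_j$ and $\zeta\ell$ are Lipschitz, and
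\[
X_j[f(\cdot+y)]=(X_jf)(\cdot+y)+\big(a_j-a_j(\cdot+y)\big)(\partial_tf)(\cdot+y).
\]
Consequently
\begin{equation}\label{shift}
\tn{f(\cdot+y)}\lesssim\tn f\qquad\text{for }|y|\le5\delta.
\end{equation}

We check that $\tn b\lesssim1$. By \eqref{b1}, \eqref{b2} and $\partial_{x_j}=X_j-a_j\partial_t$, it is enough to show that $\int\zeta\ell\,|\delta\partial_tb|^2\lesssim\delta$. Because of the location of the spectrum, $\delta\partial_tb=\int K(s)\,b(x',t-\delta s)\,ds$ for a fixed Schwartz function $K$. Also
\[
\int\zeta\ell\,|b(x',t-\delta s)|^2\,dx\lesssim\delta(1+|s|)
\]
by \eqref{b2}, so Minkowski's inequality gives the bound.

\emph{Definition of $v$.} The spectra of $b$ and $\overline b$ are disjoint, so $\|\Re b\|^2=1/2$. Let $f=\pm\Re b$, with the sign chosen so that the positive part satisfies $\|f_+\|\ge1/2$. Let $y_0=(0,\pi\delta)\in\R^{d-1}\times\R$. Since $|e^{i\pi\xi}+1|\le0.07$ on $[1,1.02]$,
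\[
\|f(\cdot+y_0)+f\|\le0.07.
\]
Let $F$ be the convolution of $f$ with a standard mollifier of radius $\sigma\delta$. As $\|\nabla f\|\lesssim1/\delta$, we can fix $\sigma\in(0,1)$, independent of $\delta$, so that $\|F-f\|\le0.01$. Define
\[
G(x)=\Big(\fint_{|y|<5\delta}f(x+y)^2\,dy\Big)^{1/2},\qquad w=\Big(\min\{F,-F(\cdot+y_0)\}-\frac G{10}\Big)_+,
\]
and $v=\zeta w$.

\emph{Energy.} The function $G$ is Lipschitz. For every vector field $X$ we have, almost everywhere, $|XG|^2\le\fint|X[f(\cdot+y)]|^2dy$. So \eqref{shift} shows that $F$, $F(\cdot+y_0)$ and $G$ are bounded for $\tn\cdot$. The same is then true of $w$, and $\EE_\delta(v)\lesssim\tn w^2\lesssim1$. Next, $\|G\|=\|f\|<1$ and
\[
|w-f_+|\le|F-f|+|F(\cdot+y_0)+f|+G/10,
\]
so that $\|w-f_+\|\le0.2$. By the last bound in \eqref{b1}, $\|v\|\ge1/4$ in coordinates when $\delta$ is small.

\emph{Porosity.} By the Cauchy--Schwarz inequality, there is a constant $C_1$ such that $|\nabla F|\le C_1G(x)/\delta$ on the ball $B(x,4\delta)$, for every $x$. Let $c_1=\min\{1/2,1/(10C_1)\}$. If $w(x)>0$, then $F(x+y_0)<-G(x)/10$. Hence $F<0$, and so $w=0$, on $B(x+y_0,c_1\delta)$.

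Let $V$ be the open $(c_1\delta/4)$-neighborhood of $\{v>0\}$ in coordinates. We have shown that $V+y_0$ is at distance at least $c_1\delta/2$ from $V$. For small $\delta$ both sets lie in a fixed compact subset of $O$, where coordinate and Euclidean distances are comparable. So there are constants $C_2,c_2>0$ such that each point of $V$ is within $C_2\delta$ of a point of $M$ whose distance from $V$ is at least $c_2\delta$.

An arbitrary point of $M$ is either at distance at least $c_2\delta$ from $V$, or within $c_2\delta$ of a point of $V$. Thus $V$ is $(c_2/C)$-porous at scale $C\delta$ for every $C\ge C_2+c_2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}

Suppose that $N_{n-1}$ is not compact. By Proposition \ref{scalar}, $M$ is not horizontally compact. Apply Lemma \ref{porous} and then Lemma \ref{divisor}. For arbitrarily small $\delta$ we obtain a complex hypersurface $Z\subseteq\{\delta<r<2\delta\}$, with $\lambda(Z)$ bounded independently of $\delta$, whose projection is $c$-porous at scale $C\delta\geq2\delta$. This gives (i)--(iii).

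Conversely, let $Z_k\subseteq\C^n$ satisfy (i)--(iii), where we may assume that $c\le1$. Lemma \ref{shadow}, with $c/2$ in place of $c$, gives functions $m_k$ with $\|m_k\|=1$ and $\|m_k\|_H\lesssim1$. By (iii), for each $x\in M$ there is $y\in M$ with $|y-x|\le\delta_k$ such that $m_k=0$ on $M\cap B(y,c\delta_k/2)$.

So the zero set of $m_k$ fills a fixed fraction of $M\cap B(x,2\delta_k)$, for every $x$. Its indicator function $\theta_k$ converges weak-$*$ in $L^\infty(M)$, along a subsequence, to a function $\theta$ that is bounded below by a constant $c'>0$. If a further subsequence of $m_k$ converged to $m$ in $L^2$, we would have
\[
0=\lim\int_M\theta_km_k^2=\int_M\theta m^2\ge c',
\]
which is absurd. Hence $M$ is not horizontally compact, and $N_{n-1}$ is not compact by Proposition \ref{scalar}.\qed

\section{Proof of Theorem \ref{second}}\label{proof2}

For a smooth function $U\ge0$ on $M$ and $R>0$, let
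\[
\mu_U(R):=\inf\left\{\int_M|\nabla_Hm|^2+RUm^2\colon m\in C^\infty(M,\R),\ \|m\|=1\right\}.
\]
This is nondecreasing in $R$. The next lemma turns an $L^2$ bound into the pointwise inequality \eqref{Pt}.

\begin{lem}\label{super}
If $\mu_U(R)\to+\infty$ as $R\to+\infty$, then the compact set $\{U\le\ell\}\subseteq M$ has property $\Pt$.
\end{lem}

\begin{proof}
Let $Y_1,\dots,Y_{2n}$ be the orthogonal projections onto $H$ of the coordinate vector fields of $\R^{2n}$. Then $|\nabla_Hm|^2=\sum(Y_jm)^2$. Put $\LL=-\sum Y_j^*Y_j$, with adjoints taken in $L^2(M)$.

Fix an even integer $s>d/2+2$. Let $\Lambda=(1-\Delta_M)^{s/2}$, where $\Delta_M$ is the Laplace--Beltrami operator. We can write $[\Lambda,Y_j^*Y_j]=Y_j^*B_j+B_j'$, with differential operators $B_j,B_j'$ of order $s$. So there is $C_0$, depending only on $M$, such that
\begin{equation}\label{KN}
-\langle\Lambda\LL\psi,\Lambda\psi\rangle\ge\tfrac12\|\nabla_H\Lambda\psi\|^2-C_0\|\Lambda\psi\|^2
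\end{equation}
for all smooth real $\psi$.

\emph{A positive supersolution.} Given $A>0$, choose $R$ with $\mu_U(R)\ge2(A+C_0+1)$. For $\eta>0$ consider the elliptic equation
\begin{equation}\label{reg}
(-\LL-\eta\Delta_M+RU-A)\psi=1.
\end{equation}
The operator is self-adjoint and bounded below by $1$. So there is a smooth real solution, with $\|\psi\|\le\|1\|$. Testing \eqref{reg} against the negative part of $\psi$ shows that $\psi\ge0$. At a zero of $\psi$ the left-hand side would be nonpositive, so $\psi>0$.

Apply $\Lambda$ to \eqref{reg} and pair with $\Lambda\psi$. The term containing $\eta$ is nonnegative, and $[\Lambda,U]$ has order $s-1$. From \eqref{KN} we obtain
\[
\tfrac12\mu_U(R)\|\Lambda\psi\|^2\le(A+C_0)\|\Lambda\psi\|^2+C_R\big(\|\psi\|_{W^{s-1}}+1\big)\|\Lambda\psi\|,
\]
with $C_R$ independent of $\eta$. By the choice of $R$ and interpolation, $\psi$ is bounded in $W^s(M)$, and hence in $C^2(M)$, uniformly in $\eta$. Fix $\eta$ so small that $|\eta\Delta_M\psi|\le1$. Then $-\LL\psi+RU\psi\ge A\psi$, and $\phi=-\log\psi$ satisfies
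\begin{equation}\label{phi}
\LL\phi\ge A-RU+|\nabla_H\phi|^2.
\end{equation}

\emph{Passage to the complex Hessian.} Extend $\phi$ to be constant along normals. With $\partial_{Y}$ denoting the Euclidean derivative along $Y$, we have on $M$
\[
\Delta_H\phi=\sum_jY_j^2\phi-\Big\langle\sum_j\partial_{Y_j}Y_j,\nabla\phi\Big\rangle,\qquad\LL\phi=\sum_jY_j^2\phi+(\operatorname{div}_MY_j)Y_j\phi.
\]
The gradient of $\phi$ has no component along $\nu$. Moreover
\[
\sum_j\langle\partial_{Y_j}Y_j,T\rangle=\sum_j\Hess\rho\,(Y_j,JY_j)=0,
\]
because the Hessian is symmetric and $J|_H$ is antisymmetric. Hence $|\Delta_H\phi-\LL\phi|\lesssim|\nabla_H\phi|$, with a constant depending only on $M$.

Let $\phi_0=\phi+R\rho$. Since $\Delta_H\rho=\ell$ and $\nabla_H\rho=0$, inequality \eqref{phi} gives
\[
\Delta_H\phi_0-\tfrac12|\nabla_H\phi_0|^2\ge A-C(M)\qquad\text{on }\{U\le\ell\}.
\]
If $H$ is replaced by any complex hyperplane $W$, the left-hand side changes by at most $C'|\nabla_W\rho|$, where $C'$ depends on $\phi_0$. On $M$ we have $\nabla(\rho^2)=0$ and $\Delta_W(\rho^2)=2|\nabla_W\rho|^2$. So, for $B$ large, $\phi_1=\phi_0+B\rho^2$ satisfies
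\[
\Delta_W\phi_1-\tfrac12|\nabla_W\phi_1|^2>A-C(M)-1
\]
for all $W$, first on $\{U\le\ell\}$ and then in a neighborhood of this set. As $A$ is arbitrary, the functions $\phi_1/2$ verify \eqref{Pt}.
\end{proof}

We also need the following observation.

\begin{lem}\label{limit}
If $M$ is horizontally compact and $\mu_U$ is bounded, then there is a real $m\in L^2(M)$ with $\|m\|=1$, $Um=0$, and $\nabla_Hm\in L^2$ in the sense of distributions.
\end{lem}

\begin{proof}
Almost minimizers $m_R$ for $\mu_U(R)$ are bounded for $\|\cdot\|_H$, and $\int Um_R^2\to0$ as $R\to\infty$. Take an $L^2$ limit of a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
(1) Let $K\subseteq M$ be compact and null, and choose a smooth $U\ge0$ whose zero set is $K$. By Proposition \ref{scalar}, $M$ is horizontally compact. No nonzero $m\in L^2$ satisfies $Um=0$, so $\mu_U$ is unbounded by Lemma \ref{limit}. Since $K\subseteq\{U\le\ell\}$, Lemma \ref{super} gives the conclusion.

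(3) Suppose that \eqref{Pt} holds in a neighborhood of $M$ containing $Z$. For $h\in C_c^\infty(Z,\R)$,
\begin{align*}
\int_Zh^2\big(A+|\nabla_{TZ}\phi|^2\big)&\le\int_Zh^2\Delta_{TZ}\phi=-2\int_Zh\langle\nabla h,\nabla_{TZ}\phi\rangle\\
&\le\int_Z|\nabla h|^2+h^2|\nabla_{TZ}\phi|^2.
\end{align*}
So $\lambda(Z)\ge A$. Thus $\Pt$ is incompatible with (i) and (ii).

Conversely, suppose that $M$ does not have property $\Pt$. By Lemma \ref{super} with $U=\ell$, the function $\mu_\ell$ is bounded. If $M$ is not horizontally compact, the required hypersurfaces come from Proposition \ref{scalar} and Theorem \ref{main}.

Otherwise, Lemma \ref{limit} gives $m\neq0$, supported in $\Sigma$, with $\nabla_Hm\in L^2$. After multiplying by a cutoff we may assume that $m$ is supported in a chart. Let $v_\delta$ be its mollification at scale $\delta$. Then $\|v_\delta\|\to\|m\|$ and $\delta\|\nabla v_\delta\|\lesssim1$, while $\|X_jv_\delta\|\lesssim1$ by Friedrichs' lemma. On the support of $v_\delta$ we have $\ell\lesssim\delta$. Hence $\EE_\delta(v_\delta)\lesssim\|v_\delta\|^2$, and Lemma \ref{divisor} gives hypersurfaces satisfying (i) and (ii).

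(2) If $N_{n-1}$ is compact and $\Sigma$ is null, the proof of (1) with $U=\ell$ shows that $\{U\le\ell\}=M$ has property $\Pt$. The converse is McNeal's theorem, which also follows from (3) and Theorem \ref{main}.
\end{proof}

\appendix

\section{Commutators with Fourier multipliers}

\begin{prop}\label{comm}
Let $a\in C_c^\infty(\R^d)$, $p\in C_c^\infty(\R)$ and $\tau\ge1$. Put $P=p(D/\tau)$ and $\widetilde p(\xi)=-\xi p'(\xi)$. Then, in the operator norm of $L^2(\R^d)$,
\[
\|[a,P]\|\lesssim\tau^{-1},\qquad\big\|[a,P]\partial_t-(\partial_ta)\,\widetilde p(D/\tau)\big\|\lesssim\tau^{-1},
\]
uniformly for $p$ in a bounded subset of $C_c^\infty(\R)$. In particular $[X_j,P]=[a_j,P]\partial_t$ is bounded uniformly in $\tau$.
\end{prop}

\begin{proof}
We omit the variable $x'$. Let $K$ be the Schwartz function with $p(\xi)=\int K(s)e^{-is\xi}ds$. Then
\[
[a,P]f(t)=\int K(s)\big(a(t)-a(t-s/\tau)\big)f(t-s/\tau)\,ds,
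\]
and the first bound follows from Minkowski's inequality. Integrating by parts in $s$,
\[
[a,P]\partial_tf(t)=\int\Big(K'(s)\,\tau\big(a(t)-a(t-s/\tau)\big)+K(s)\,\partial_ta(t-s/\tau)\Big)f(t-s/\tau)\,ds.
\]
By Taylor's formula, the expression in large parentheses equals $(sK)'(s)\,\partial_ta(t)$, up to $O\big(\tau^{-1}(s^2|K'(s)|+|sK(s)|)\big)$. The Fourier transform of $(sK)'$ is $\widetilde p$, which gives the second bound.
\end{proof}

\section{Approximation by smooth divisors}

We recall a theorem of Lelong, in the form of Theorem 4.2.13 of \cite{Hor94}. On a pseudoconvex domain $\Omega$, every plurisubharmonic function is a limit in $L^1_{\rm loc}(\Omega)$ of functions $N^{-1}\log|f|$, with $N$ a positive integer and $f\not\equiv0$ holomorphic in $\Omega$.

\begin{prop}\label{lelong}
Let $\Psi\not\equiv-\infty$ be plurisubharmonic on a pseudoconvex domain $\Omega$. There are numbers $\eps_j>0$ and smooth, possibly empty, complex hypersurfaces $Z_j$, closed in $\Omega$, such that
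\[
\eps_j\int_{Z_j}\Theta\longrightarrow\int_\Omega i\partial\dbar\Psi\wedge\Theta
\]
for every smooth compactly supported $(n-1,n-1)$-form $\Theta$.
\end{prop}

\begin{proof}
Choose $N_j^{-1}\log|f_j|\to\Psi$ in $L^1_{\rm loc}$. For fixed $j$, $\log|f_j-w|\to\log|f_j|$ in $L^1_{\rm loc}$ as $w\to0$. By Sard's theorem we may therefore assume that $0$ is a regular value of each $f_j$. The Poincar\'e--Lelong formula gives the claim with $Z_j=\{f_j=0\}$ and $\eps_j=\pi/N_j$.
\end{proof}

\end{document}
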